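\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\lev}{\mathfrak{l}}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\hv}{\mathsf{h}^\vee}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\zz}{\mathsf{z}}
\newcommand{\cc}{\mathbf{c}}
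\newcommand{\Wq}{\mathbf{W}}
\newcommand{\Aq}{\mathbf{A}}
\newcommand{\weyl}{\mathbb{V}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Hom}{\operatorname{Hom}}

\title{Quantum Hamiltonian reductions of simple affine vertex algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, for every simple Lie algebra and every level, the nilpotent orbits at which the quantum Hamiltonian reduction of the simple affine vertex algebra is non-zero. They form the closure of a single orbit, given explicitly by a duality of Barbasch--Vogan type. This proves the nilpotent part of the conjecture of Shan, Yan and Zhao on associated varieties, and does so in all types. In particular, the associated variety of every quasi-lisse simple affine vertex algebra is irreducible, as conjectured by Arakawa and Moreau.
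\end{abstract}
\maketitle

\section{Introduction}

Let $\g$ be a finite-dimensional simple complex Lie algebra and $\V^\kk(\g)$ its universal affine vertex algebra at level $\kk$. Each nilpotent orbit $\OO\subset\g$ defines a quantum Hamiltonian reduction functor $\HH_\OO$ \cite{FF90,KRW03}, which sends $\V^\kk(\g)$ to the $\W$-algebra $\W^\kk(\g,\OO)$. These functors are organised by the closure order. For many pairs $\OO_1\leq\OO_2$, the second $\W$-algebra is a reduction of the first \cite{BN25,FN25,GJ25}. In particular, Fasquel and Nakatsuka \cite{FN25} proved that in type $A$, at generic level, one can pass from any orbit to any larger one by successive reductions.

The levels which matter most in representation theory and in the 4d/2d duality are not generic. There $\V^\kk(\g)$ has a proper simple quotient $\LL_\kk(\g)$, and its reductions may vanish once the orbit is large enough. The basic question is therefore
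\begin{center}
\emph{for which triples $(\g,\kk,\OO)$ is $\HH_\OO(\LL_\kk(\g))$ non-zero?}
\end{center}
By a theorem of Arakawa \cite{Ara15}, this happens exactly when $\OO$ lies in the associated variety $X_{\LL_\kk(\g)}\subset\g$. So the question asks for the intersection of this variety with the nilpotent cone $\N$. It is the affine counterpart of finding the Whittaker models of a representation \cite{GGS17}, or the associated variety of a primitive ideal.

The answer is known at admissible levels \cite{Ara15} and for various non-admissible families, see for instance \cite{ADFLM,AM17,AM18a}. For simply-laced $\g$, Shan, Yan and Zhao have conjectured a formula for $X_{\LL_\kk(\g)}$, first at integer levels \cite{SYZ25} and then at rational levels \cite{SYZ26a,SYZ26b}. The levels at which $\LL_\kk(\g)$ is quasi-lisse, that is $X_{\LL_\kk(\g)}\subset\N$, are the subject of \cite{ADS26}. Arakawa and Moreau conjectured that the variety is irreducible at these levels \cite{AM18b}.

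\subsection*{Main results}
Set $\kappa=\kk+\hv$. If $\kappa\notin\Q_{\geq0}$, then $\V^\kk(\g)$ is simple \cite{GK07}, and if $\kappa=0$, then $X_{\LL_\kk(\g)}=\N$ \cite{Ara12}. No reduction vanishes in these cases. From now on,
\[
\kappa=p/q\qquad\text{with $p,q$ coprime positive integers.}
\]
Identify a Cartan subalgebra $\h$ with $\h^*$ so that long roots have square length $2$. For a root $\alpha$, put
\[
r_\alpha=2/(\alpha,\alpha),\qquad q_\alpha=q/\gcd(q,r_\alpha).
\]
Let $\g^\sharp$ be the simple Lie algebra with Cartan subalgebra $\h^*$ and roots $q_\alpha\alpha^\vee\in\h$. It is the Langlands dual of $\g$ if $q$ is coprime to the lacing number, and is isomorphic to $\g$ otherwise.

For $\lambda\in\h^*$, let $\OO(\lambda)\subset\g$ be the dense orbit in the associated variety of the maximal ideal of $U(\g)$ with infinitesimal character $\lambda$. Define $\OO^\sharp(\xi)\subset\g^\sharp$ for $\xi\in\h$ in the same way. Both are computed by a finite recipe in the Weyl group, recalled in \eqref{eq:maximal}. For a nilpotent orbit $\OO$ in either Lie algebra, let $x_\OO$ be half the neutral element of an $\sll_2$-triple, taken in the Cartan subalgebra. We obtain two maps between the nilpotent orbits of $\g$ and of $\g^\sharp$:
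\[
\dd(\OO)=\OO^\sharp(x_\OO)\quad(\OO\subset\g),\qquad
\dd^\sharp(\OO')=\OO(x_{\OO'})\quad(\OO'\subset\g^\sharp).
\]
For $q=1$ they are the Barbasch--Vogan duality \cite{BV85}. In general they are a form of the covering duality of Gao, Liu, Lo and Shahidi \cite{GLLS}. Finally, with $\rho$ the Weyl vector, set
\[
\OO^\sharp_\kappa=\OO^\sharp(\rho/\kappa),\qquad \OO_\kappa=\dd^\sharp(\OO_\kappa^\sharp).
\]

\begin{theorem}\label{thm:main}
For every simple Lie algebra $\g$, every $\kappa\in\Q_{>0}$ and every nilpotent orbit $\OO\subset\g$,
\[
\HH_\OO(\LL_\kk(\g))\neq0\iff \OO^\sharp_\kappa\leq\dd(\OO)\iff\OO\leq\OO_\kappa.
\]
Hence $X_{\LL_\kk(\g)}\cap\N=\overline{\OO}_\kappa$.
\end{theorem}

For simply-laced $\g$, this is the nilpotent part of the conjecture of Shan, Yan and Zhao. We do not determine the non-nilpotent points of $X_{\LL_\kk(\g)}$, which their conjecture also predicts. When there are none, we obtain the whole variety.

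\begin{corollary}\label{cor:main}
If $\LL_\kk(\g)$ is quasi-lisse, then $X_{\LL_\kk(\g)}=\overline{\OO}_\kappa$. In particular, this variety is irreducible. Moreover, $\HH_\OO(\LL_\kk(\g))$ is non-zero and lisse if and only if $\OO=\OO_\kappa$, and the simple $\W$-algebra $\W_\kk(\g,\OO_\kappa)$ is lisse.
\end{corollary}

The first equivalence in Theorem \ref{thm:main} comes from a criterion which holds for every quotient of $\V^\kk(\g)$ (Theorem \ref{thm:criterion}). The second is a statement about nilpotent orbits alone. We deduce it, with no case-by-case analysis, by applying the same criterion to other quotients at other levels.

\begin{theorem}\label{thm:duality}
For all nilpotent orbits $\OO\subset\g$ and $\OO'\subset\g^\sharp$,
\[
\OO'\leq\dd(\OO)\iff\OO\leq\dd^\sharp(\OO').
\]
\end{theorem}

The idea that two-sided cells of an affine Weyl group govern $\LL_\kk(\g)$ is taken from \cite{BKK24,SYZ25}. Dhillon and F{\ae}rgeman have also announced a description of ideals of $\V^\kk(\g)$ by cells. None of these results is used in the proofs. Testing a representation on the finite parabolic subgroups of an affine Weyl group is the method of \cite{CMO,KOW} for wavefront sets of $p$-adic groups. Proposition \ref{prop:Qc} adapts a standard argument on Duflo involutions in category $\mathcal O$.

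\subsection*{Organisation of the paper}
In \S\ref{sec:prelim} we state the results that we use on cells, primitive ideals and $\W$-algebras. In \S\ref{sec:hw} we produce nilpotent orbits in associated varieties from highest weight modules. The non-vanishing criterion is proved in \S\ref{sec:qhr}, and the main results in \S\ref{sec:proof}. Examples are given in \S\ref{sec:examples}.

\section{Preliminaries on cells and $\W$-algebras}\label{sec:prelim}

\subsection{Simple Lie algebras}
Let $\Delta\supset\Delta^+$ be the roots and the positive roots of $\g$, and $W$ the Weyl group, which is also that of $\g^\sharp$. The integer $q_\alpha$ is the denominator of $\kappa r_\alpha$. Applied to $\g^\sharp$ with the same $q$, the construction of the introduction gives the same integers $q_\alpha$ and returns $\g$. Thus $\g$ and $\g^\sharp$ play symmetric roles.

For $\xi\in\h_\R$, put
\[
\g_\xi=\h\oplus\bigoplus_{\alpha(\xi)\in\Z}\g_\alpha,\qquad
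W_\xi=\langle s_\alpha\mid\alpha(\xi)\in q_\alpha\Z\rangle .
\]
The group $W_\xi$ is the integral Weyl group of $\xi$ as a weight of $\g^\sharp$. We call $\xi$ \emph{integral} if $\g_\xi=\g$. In that case $W_\xi$ is also the integral Weyl group of the weight $\kappa\xi$ of $\g$, since $\langle\kappa\xi,\alpha^\vee\rangle=\kappa r_\alpha\alpha(\xi)$.

\subsection{Cells}\label{sec:cells}
For a finite or affine Weyl group, let $C_w=\sum_{z\leq w}P_{z,w}(1)\,z$ be the Kazhdan--Lusztig basis of the group algebra. Its structure constants are non-negative. Write $v\preceq_Lw$ if $C_w$ occurs in $hC_v$ for some element $h$ of the group algebra. By positivity, $h$ may be taken to be a product of elements $C_s=1+s$. Define $\preceq_R$ and the two-sided preorder $\preceq$ likewise. These are opposite to Lusztig's preorders, so the identity is the smallest element. Their equivalence classes are the left, right and two-sided cells. We use the following facts.
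\begin{itemize}
\item[(C1)] If $w=uv$ and the lengths add, then $u\preceq_Rw$ and $v\preceq_Lw$. If $v\preceq_Lw$ (resp.\ $v\preceq_Rw$), every right (resp.\ left) descent of $v$ is one of $w$.
\item[(C2)] A left cell and a right cell in the same two-sided cell intersect \cite[\S3.1]{Lus87}.
\item[(C3)] Write $w=w_Kw'$ with $w_K$ in the standard parabolic subgroup of type $K$ and $w'$ shortest in its coset. If $z$ lies in this subgroup and $z\preceq_Rw$, then $z\preceq_Rw_K$ in the subgroup \cite{Gec03}.
\end{itemize}

Two-sided cells of a finite Weyl group are labelled by special representations $E$, the cell of the identity by the trivial one \cite{Lus84}. Let $E^\dagger$ be the special representation in the family of $E\otimes\sgn$, so that $E^{\dagger\dagger}=E$. We write $j$ for truncated induction, which is transitive.
\begin{itemize}
\item[(C4)] The cell of the longest element has label $\sgn$. A cell with label $E$ in a standard parabolic subgroup is contained in the cell with label $jE$.
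\item[(C5)] The subquotient of the group algebra spanned by the $C_z$, for $z$ in the cell with label $E^\dagger$, contains $E$.
\end{itemize}

\subsection{Primitive ideals}
Let $\m$ be a reductive Lie algebra, $W'$ the integral Weyl group of one of its weights, and $E$ a special representation of $W'$. Then $j_{W'}^{W(\m)}E$ is the Springer representation of a nilpotent orbit $\OO_\m[W',E]$. Here the regular orbit corresponds to the trivial representation. We abbreviate this orbit to $\OO[W',E]$ for $\m=\g$ and to $\OO^\sharp[W',E]$ for $\m=\g^\sharp$. If $W'$ is the Weyl group of a Levi subalgebra, $\OO_\m[W',\sgn]$ is its Richardson orbit.

Let $L_\m(\lambda)$ be the simple module of highest weight $\lambda-\rho_\m$. We call $\lambda$ dominant if $\langle\lambda,\alpha^\vee\rangle\notin\Z_{<0}$ for all positive roots $\alpha$.

\begin{theorem}[\cite{BV82,BV83,Hot84,Jos85}]\label{thm:primitive}
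Let $\lambda$ be dominant with integral Weyl group $W'$. Let $w\in W'$ be longest in its coset modulo the stabiliser of $\lambda$, and let $E$ label its two-sided cell. The associated variety of the annihilator of $L_\m(w\lambda)$ is the closure of $\OO_\m[W',E^\dagger]$. This orbit increases weakly as the cell increases for $\preceq$.
\end{theorem}

The maximal ideal with infinitesimal character $\lambda$ is the annihilator of $L_\m(\lambda)$. Hence, if $W_0$ is the stabiliser of $\xi$ in $W$,
\begin{equation}\label{eq:maximal}
\OO^\sharp(\xi)=\OO^\sharp\big[W_\xi,(j_{W_0}^{W_\xi}\sgn)^\dagger\big],
\qquad\text{and in particular}\qquad
\OO_\kappa^\sharp=\OO^\sharp[W_{\rho/\kappa},\sgn].
\end{equation}

\subsection{Affine Weyl groups}
Let $\widehat W$ be generated by the reflections of $\h_\R$ in the hyperplanes $\alpha(y)=n$ with $n\in\Z$. Let $\Wq\subset\widehat W$ be generated by those with $n\in q_\alpha\Z$. It is the semidirect product of $W$ with the root lattice of $\g^\sharp$. Denote by $A\subset\Aq$ the fundamental alcoves of $\widehat W$ and $\Wq$. The set
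\[
\mathcal U=\{u\in\widehat W\mid u^{-1}A\subset\Aq\}
\]
represents the cosets $\widehat W/\Wq$.

The stabiliser $\Wq_\xi$ of a point $\xi$ maps isomorphically onto $W_\xi$. If $g\in\Wq$ moves $\xi$ into $\overline\Aq$, then $g\Wq_\xi g^{-1}$ is a standard parabolic subgroup $\Wq_K$. For a special representation $E$ of $W_\xi$, let $\cc(\xi,E)$ be the two-sided cell of $\Wq$ containing the cell of $\Wq_K$ with label $E$.

\begin{theorem}[\cite{Bez09,Lus89,LX88}]\label{thm:lusztig}
There is a bijection $\cc\mapsto\OO^\sharp_\cc$ from the two-sided cells of $\Wq$ to the nilpotent orbits of $\g^\sharp$ such that
\[
\cc\preceq\cc'\iff\OO^\sharp_\cc\geq\OO^\sharp_{\cc'},\qquad\quad
\OO^\sharp_{\cc(\xi,E)}=\OO^\sharp[W_\xi,E].
\]
Every two-sided cell contains an element $w$ which is shortest in $Ww$.
\end{theorem}

\subsection{$\W$-algebras}
Let $Q$ be a quotient of $\V^\kk(\g)$ by an ideal $I$. Zhu's $C_2$-algebra of $\V^\kk(\g)$ is $\C[\g]$, and $X_Q\subset\g$ is the zero locus of the image of $I$. Let $\KL^\kk(\g)$ be the Kazhdan--Lusztig category. For a dominant integral weight $\mu$, let $\weyl_\mu$ be the Weyl module, $\mathbb L_\mu$ its simple quotient, and $\chi_\mu$ the character of its top space. The top space has conformal weight
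\[
h_\mu=(|\mu+\rho|^2-|\rho|^2)/2\kappa.
\]

Fix an $\sll_2$-triple $(e,2x,f)$ with $x\in\h$, and write $\HH_f$ for the reduction $\HH_\OO$ at the orbit $\OO\ni f$. We take characters $\operatorname{tr}(\zz\,\tau^{L_0})$ of reductions, where $\zz$ runs over a subtorus of $\exp\h$ centralising the triple. We recall the following from \cite[\S4]{Ara15} and \cite[\S3]{KRW03}.
\begin{itemize}
\item[(R1)] The functor $\HH_f$ is exact on $\KL^\kk(\g)$ and commutes with direct limits.
\item[(R2)] The associated variety of $\HH_f(Q)$ is the intersection of $X_Q$ with the Slodowy slice at $f$. In particular, $\HH_f(Q)\neq0$ if and only if $f\in X_Q$.
\item[(R3)] $\ch\HH_f(\weyl_\mu)=\tau^{h_\mu}\chi_\mu(\zz\tau^{-x})\,\ch\W^\kk(\g,f)$.
\end{itemize}

\begin{lemma}\label{lem:additive}
Let $M$ be a quotient of a Weyl module, with $\ch M=\sum_\mu m_\mu\ch\weyl_\mu$. Then
\[
\ch\HH_f(M)=\sum_\mu[M:\mathbb L_\mu]\ch\HH_f(\mathbb L_\mu)
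=\ch\W^\kk(\g,f)\sum_\mu m_\mu\tau^{h_\mu}\chi_\mu(\zz\tau^{-x}).
\]
Each power of $\tau$ receives finitely many contributions.
\end{lemma}
\begin{proof}
By (R3), the conformal weights of $\HH_f(\weyl_\mu)$ are at least $h_\mu-|\mu||x|$. Since $\kappa>0$, the infimum $b(n)$ of these bounds over all $\mu$ with $h_\mu\geq n$ tends to infinity with $n$.

For each $n$, the module $M$ has a finite filtration whose subquotients are simple or have all conformal weights at least $n$. A subquotient of the second kind is a union of finite extensions of quotients of modules $\weyl_\mu$ with $h_\mu\geq n$. By (R1), its reduction has weights at least $b(n)$. This gives the first equality. Apply it to the Weyl modules and invert the unitriangular matrix $[\weyl_\mu:\mathbb L_{\mu'}]$ to obtain the second.
\end{proof}

\section{Highest weight modules}\label{sec:hw}
In this section, $Q$ is the quotient of $\V^\kk(\g)$ by an ideal $I$. A smooth $\widehat\g$-module of level $\kk$ is a $Q$-module exactly when it is killed by all modes of elements of $I$.

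\subsection{Characters}
For $y\in\h_\R$, let $M(y)$ be the Verma module of level $\kk$ whose highest weight has finite part $\kappa y-\rho$, graded by the Sugawara operator. Let $L(y)$ be its simple quotient. The shifted highest weight pairs with the coroot of $\alpha+n\delta$ to give $\kappa r_\alpha(\alpha(y)+n)$. So the dot action of $\widehat W$ becomes its usual action on $y$.

We have $\LL_\kk(\g)=L(\rho/\kappa)$, and its integral Weyl group is $\Wq$. Let $y_0\in\overline\Aq$ be the $\Wq$-conjugate of $\rho/\kappa$. Let $\Wq_J$ be its stabiliser, $w_J$ the longest element of $\Wq_J$, and $\Wq^J$ the set of elements $w$ which are \emph{longest} in $w\Wq_J$. The composition factors of $\V^\kk(\g)$ are among the modules $L(wy_0)$ with $w\in\Wq^J$.

For $y\in\widehat Wy_0$, write
\[
\ch L(y)=\sum_{y'\in\widehat Wy_0}F_y(y')\ch M(y').
\]
The left ideal $\C[\Wq]C_{w_J}$ has the basis $(C_w)_{w\in\Wq^J}$. It also has the basis formed by the elements $zC_{w_J}$, which we identify with the points $zy_0$. Thus functions on $\Wq y_0$ are linear forms on this left ideal. The character formula of Kashiwara and Tanisaki, stated with inverse Kazhdan--Lusztig polynomials in \emph{loc.\ cit.}, takes the following form.

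\begin{theorem}[{\cite[Theorem 1.1]{KT00}}]\label{thm:KT}
For $w\in\Wq^J$, the function $F_{wy_0}$ is supported on $\Wq y_0$, and
\[
F_{wy_0}(C_v)=\delta_{v,w}\qquad(v\in\Wq^J).
\]
For $u\in\mathcal U$, the function $F_{uwy_0}$ is the translate of $F_{wy_0}$ by $u$.
\end{theorem}

The last assertion holds because $uy_0$ is dominant for its integral Weyl group $u\Wq u^{-1}$, whose simple reflections are the conjugates of those of $\Wq$.

\subsection{Twisting}
\begin{proposition}\label{prop:twist}
Let $v,w\in\Wq^J$ with $v\preceq_Lw$, and let $u\in\mathcal U$. If $L(wy_0)$ is a $Q$-module, then so is $L(uvy_0)$.
\end{proposition}
\begin{proof}
Every function on $\widehat Wy_0$ has a unique expansion $\sum_ya_yF_y$, which is finite at each point. By Theorem \ref{thm:KT}, each coefficient $a_y$ is a finite linear combination of values of the function. Let $\mathcal K$ be the space of functions for which $a_y=0$ unless $L(y)$ is a $Q$-module. It is closed under pointwise limits. We claim that it is stable under $\widehat W$. It suffices to show that $sF_y\in\mathcal K$ when $s$ is a simple reflection of $\widehat W$ and $M=L(y)$ is a $Q$-module.

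Let $\phi$ be the negative simple root vector of $s$, and $M\to M[\phi^{-1}]$ the Ore localisation. Twist its cokernel and its kernel by a lift of $s$ to an automorphism of $\widehat\g$. We obtain the values $T_sM$ and $\mathrm L_1T_sM$ of Arkhipov's twisting functor and of its derived functor, see \cite{AS03,Ara04}. They lie in category $\mathcal O$, and
\begin{equation}\label{eq:twist}
\ch T_sM-\ch\mathrm L_1T_sM=\sum_{y'}F_y(y')\ch M(sy').
\end{equation}
Indeed, on restriction to the Levi subalgebra of semisimple rank one attached to $s$, this is the usual formula for $\sll_2$ in each degree.

The span $\mathcal I$ of the modes of elements of $I$ is stable under $\ad\widehat\g$, and real root vectors act on it locally nilpotently. For $X\in\mathcal I$ and $m\in M$, the vector $X\phi^{-n}m$ is a finite linear combination of the vectors
\[
\phi^{-n-i}\big((\ad\phi)^iX\big)m=0.
\]
Hence $M[\phi^{-1}]$ is a $Q$-module. The lift of $s$ is a product of exponentials of real root vectors, so it preserves $\mathcal I$. Thus both modules in \eqref{eq:twist} are $Q$-modules, and so are their composition factors. This proves the claim.

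Since $v\preceq_Lw$, there is $g\in\Wq$ such that $C_w$ occurs in $g^{-1}C_v$. The function $ugF_{wy_0}$ lies in $\mathcal K$. By Theorem \ref{thm:KT}, the coefficient of $F_{uvy_0}$ in it is $F_{wy_0}(g^{-1}C_v)\neq0$.
\end{proof}

\subsection{Top components}
For $\xi\in\overline A$, grade $\widehat\g$ by giving the root $\alpha+n\delta$ the degree $\alpha(\xi)+n$. Positive roots have non-negative degree. Evaluation at $t=1$, with a shift of $\h$ by constants, identifies the enveloping algebra of the degree zero part at level $\kk$ with $U(\g_\xi)$ as a filtered algebra. The component of top degree of $L(y)$ is a simple highest weight $\g_\xi$-module, which we denote by $L(y)^\xi$.

\begin{lemma}\label{lem:top}
If $L(y)$ is a $Q$-module, the associated variety of the annihilator of $L(y)^\xi$ in $U(\g_\xi)$ is contained in $X_Q$.
\end{lemma}
\begin{proof}
Let $a\in I$ have conformal weight $n$ and $\h$-weight $\beta$, and let $\bar a\in\C[\g]$ be its image. We show that $\bar a$ vanishes on the variety. If $\beta(\xi)\notin\Z$, then $\bar a$ vanishes on all of $\g_\xi$. Otherwise $a$ has a mode of degree zero.

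Expand $a$ in a PBW basis. Each monomial has at most $n$ factors, and those with exactly $n$ factors make up $\bar a$. The modes of a monomial with $i$ factors are normally ordered sums of products of $i$ elements of $\widehat\g$. In the mode of degree zero, finitely many of these products act non-trivially on $L(y)^\xi$. Move their factors of positive degree to the right and those of negative degree to the left. This creates only shorter products. Hence the mode acts on $L(y)^\xi$ as an element of $U(\g_\xi)$ of order at most $n$, whose symbol of order $n$ is $\bar a|_{\g_\xi}$. This element annihilates $L(y)^\xi$.
\end{proof}

\begin{proposition}\label{prop:lower}
Let $w\in\Wq^J$ be such that $L(wy_0)$ is a $Q$-module. Let $\xi\in\h_\R$ and let $E$ be a special representation of $W_\xi$ with $\cc(\xi,E)\preceq w$. Then
\[
\OO_{\g_\xi}[W_\xi,E^\dagger]\subset X_Q.
\]
\end{proposition}
\begin{proof}
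Choose $u\in\mathcal U$ and $g\in\Wq$ such that $\xi'=ug\xi$ lies in $\overline A$. Then $g\xi\in\overline\Aq$, and its stabiliser is a standard parabolic subgroup $\Wq_K$. Take $z$ in the cell of $\Wq_K$ with label $E$.

As $z\preceq w$, the element $C_w$ occurs in $hC_zh'$ for some products $h,h'$ of elements $C_s$. Since $C_wC_{w_J}=|\Wq_J|\,C_w$, it also occurs in $hC_zh'C_{w_J}$, by positivity. So there is a $C_v$ occurring in $C_zh'C_{w_J}$ such that $C_w$ occurs in $hC_v$. This means
\[
v\in\Wq^J,\qquad z\preceq_Rv\preceq_Lw.
\]
By Proposition \ref{prop:twist}, $L(uvy_0)$ is a $Q$-module.

Write $v=v_Kv'$ as in (C3), so that $z\preceq_Rv_K$ in $\Wq_K$. The point $v'y_0$ is dominant for $\Wq_K$. If $s\in K$ fixes it, then $v'^{-1}sv'\in\Wq_J$, so $v_Ksv'$ is shorter than $v$ and $v_Ks$ is shorter than $v_K$. Hence $v_K$ is longest in its coset modulo the stabiliser of $v'y_0$.

The $\g_{\xi'}$-module $L(uvy_0)^{\xi'}$ has integral Weyl group $u\Wq_Ku^{-1}\simeq W_{\xi'}$. Its shifted highest weight is obtained by applying $uv_Ku^{-1}$ to a dominant weight. The linear part of $ug$ identifies $(\g_\xi,W_\xi)$ with $(\g_{\xi'},W_{\xi'})$. By Theorem \ref{thm:primitive}, the variety of the annihilator therefore contains a conjugate of $\OO_{\g_\xi}[W_\xi,E^\dagger]$. We conclude by Lemma \ref{lem:top}, as $X_Q$ is stable under conjugation.
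\end{proof}

\section{Quantum Hamiltonian reductions}\label{sec:qhr}
Let $\lev\supset\h$ be any Levi subalgebra containing the triple $(e,2x,f)$, with roots $\Delta_\lev$. Put $\xi=x+\zeta$, where $\zeta$ is a generic real element of the centre of $\lev$. Then $\g_\xi$ is the sum of the integer eigenspaces of $\ad x$ in $\lev$. The group $\Wq_\xi$ is generated by the reflections in the hyperplanes
\begin{equation}\label{eq:hyperplanes}
\alpha(y)=\alpha(x),\qquad\alpha\in\Delta_\lev,\quad\alpha(x)\in q_\alpha\Z.
\end{equation}
Let $\Delta_0=\{\alpha\in\Delta_\lev\mid\alpha(x)=0\}$. Its Weyl group $W_0$ is a parabolic subgroup of $W_\xi$. Set
\[
\pi=\prod_{\alpha\in\Delta_0\cap\Delta^+}\alpha,\qquad
E_f=j_{W_0}^{W_\xi}\sgn,\qquad
\cc_{f,\lev}=\cc(\xi,E_f^\dagger).
\]
The special representation $E_f$ is spanned by the $W_\xi$-translates of the polynomial $\pi$. The element $f$ is even in $\g_\xi$, so it is a Richardson element for the Levi subalgebra with roots $\Delta_0$. Hence
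\begin{equation}\label{eq:richardson}
f\in\OO_{\g_\xi}[W_0,\sgn]=\OO_{\g_\xi}[W_\xi,E_f].
\end{equation}
For $\lev=\g$ we have $\xi=x$. By \eqref{eq:maximal} and Theorem \ref{thm:lusztig},
\begin{equation}\label{eq:cf}
\OO^\sharp_{\cc_{f,\g}}=\dd(\OO),\qquad\text{where $\OO$ is the orbit of $f$.}
\end{equation}

\begin{theorem}\label{thm:criterion}
Let $Q$ be a quotient of $\V^\kk(\g)$. Then $\HH_f(Q)\neq0$ if and only if $Q$ has a composition factor $L(wy_0)$, $w\in\Wq^J$, with $\cc_{f,\lev}\preceq w$.
\end{theorem}
\begin{proof}
Suppose that such a factor exists. It is a $Q$-module. Proposition \ref{prop:lower} with $E=E_f^\dagger$ and \eqref{eq:richardson} give $f\in X_Q$. Hence $\HH_f(Q)\neq0$ by (R2).

Conversely, suppose that $\HH_f(Q)\neq0$. By Lemma \ref{lem:additive}, some composition factor $M=L(wy_0)$ of $Q$, with $w\in\Wq^J$, has non-zero reduction. Put $F=F_{wy_0}$. As $M$ lies in $\KL^\kk(\g)$, the function $F$ is anti-invariant under $W$, and
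\[
\ch M=\sum_\mu F\big((\mu+\rho)/\kappa\big)\ch\weyl_\mu.
\]
Let $\zz$ run over the connected centre of the Levi subgroup of $\lev$ in the simply connected group. By Lemma \ref{lem:additive},
\begin{equation}\label{eq:series}
\sum_\mu F\big((\mu+\rho)/\kappa\big)\,\tau^{h_\mu}\chi_\mu(\zz\tau^{-x})\neq0.
\end{equation}

The roots which are identically $1$ on $\zz\tau^{-x}$ are those of $\Delta_0$. Apply the differential operator $\prod_{\alpha\in\Delta_0\cap\Delta^+}\partial_{\alpha^\vee}$ to the numerator and to the denominator of the Weyl character formula. With $\nu=\mu+\rho$, this gives
\[
\chi_\mu(\zz\tau^{-x})=D^{-1}\sum_{v\in W}\sgn(v)\,\pi(v\nu)\,\zz^{v\nu}\,\tau^{-(v\nu,x)},
\]
where $D\neq0$ does not depend on $\mu$. For $v\nu=\kappa y$, the exponent $h_\mu-(v\nu,x)$ equals $\kappa|y-x|^2/2$ up to a constant. So \eqref{eq:series} becomes
\[
\sum_{y\in\Wq y_0}F(y)\,\pi(y)\,\zz^{\kappa y}\,\tau^{\kappa|y-x|^2/2}\neq0.
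\]
By \eqref{eq:hyperplanes}, the group $\Wq_\xi$ fixes $x$ and preserves both $\zz^{\kappa y}$ and $|y-x|$. Hence some orbit of $\Wq_\xi$ contributes non-trivially. That is, there is $y\in\Wq y_0$ with
\begin{equation}\label{eq:nonzero}
F(b\cdot y)\neq0,\qquad b=\sum_{v\in\Wq_\xi}\pi(vy)\,v\in\C[\Wq_\xi].
\end{equation}
Here $y$ is viewed as an element of $\C[\Wq]C_{w_J}$.

Let $\bar v\in W_\xi$ be the linear part of $v$. The roots in $\Delta_0$ vanish on $x$, so
\[
\pi(vy)=\pi(vy-x)=\pi\big(\bar v(y-x)\big).
\]
As a function of $v$, this is a matrix coefficient of the self-dual representation $E_f$. Thus $b$ lies in the simple block of $\C[\Wq_\xi]$ attached to $E_f$.

Conjugate $\Wq_\xi$ to a standard parabolic subgroup $\Wq_K$. Consider the $C_z$, $z\in\Wq_K$, with $z$ greater than or equal to the cell with label $E_f^\dagger$. They span a two-sided ideal of the semisimple algebra $\C[\Wq_K]$. By (C5), this ideal contains the block of $E_f$. It follows that $b\cdot y$ lies in the two-sided ideal of $\C[\Wq]$ spanned by the $C_v$ with $\cc_{f,\lev}\preceq v$. By Theorem \ref{thm:KT}, the form $F$ extracts the coefficient of $C_w$. So \eqref{eq:nonzero} forces $\cc_{f,\lev}\preceq w$.
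\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:duality}}\label{sec:proof}

\subsection{The cell of the vacuum}
Let $w_\rho\in\Wq^J$ be the element with $w_\rho y_0=\rho/\kappa$, so that $\LL_\kk(\g)=L(w_\rho y_0)$.

\begin{proposition}\label{prop:vacuum}
The elements $w_\rho$ and $w_J$ lie in the same two-sided cell. It corresponds to the orbit $\OO^\sharp_\kappa$.
\end{proposition}
\begin{proof}
We have $w_J\preceq_Lw_\rho$ by (C1). By Theorem \ref{thm:lusztig}, the two-sided cell of $w_J$ contains an element which is shortest in its coset modulo $W$ on the left. By (C2), the right cell of this element meets the left cell of $w_J$ in some $w$. By (C1), $w$ lies in $\Wq^J$ and is shortest in $Ww$. The latter means that $w\Aq$ lies in the dominant chamber.

Since $w$ is longest in $w\Wq_J$, every reflection hyperplane of $\Wq$ through $wy_0$ separates $w\Aq$ from $\Aq$. So $wy_0$ lies on no wall of the dominant chamber, and $\kappa wy_0$ is a regular dominant integral weight. Therefore
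\[
\alpha(wy_0)\geq\alpha(\rho/\kappa)=\alpha(w_\rho y_0)\qquad(\alpha\in\Delta^+).
\]
For $v=w$ or $v=w_\rho$, the hyperplanes separating $v\Aq$ from $\Aq$ are the hyperplanes $\alpha(y)=n$ with
\[
\alpha\in\Delta^+,\qquad n\in q_\alpha\Z,\qquad 0<n\leq\alpha(vy_0).
\]
Those for $w_\rho$ are thus among those for $w$. Hence $w=w_\rho v'$ with lengths adding, and $w_\rho\preceq_Rw$. As $w$ is in the cell of $w_J$, the first assertion follows.

By (C4), this cell is $\cc(\rho/\kappa,\sgn)$. The second assertion follows from Theorem \ref{thm:lusztig} and \eqref{eq:maximal}.
\end{proof}

\subsection{A quotient for each cell}
The group $\Wq$, the cells $\cc_{f,\lev}$ and the maps $\dd,\dd^\sharp$ depend on $q$ but not on $p$. To study them we may take $p$ as large as we wish. Then $y_0=\rho/\kappa$ lies in $\Aq$, and $\Wq^J=\Wq$.

The simple module $L(wy_0)$ has a projective cover $P(w)$ in category $\mathcal O$, with a finite Verma flag, and $P(1)=M(y_0)$. By BGG reciprocity and Theorem \ref{thm:KT}, the Verma multiplicities of $P(w)$ are the coefficients of $C_w$. Let $\mathcal P$ be the category of finite direct sums of these modules.

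For $p$ large, translation onto and out of the wall of a simple reflection $s\in\Wq$ gives a self-adjoint additive functor $\theta_s$ on $\mathcal P$. It acts on Verma multiplicities as right multiplication by $C_s$; see \cite{Fie03} and \cite[\S4]{Fie06}. In particular, each summand $P(v')$ of $\theta_sP(v)$ satisfies $v\preceq_Rv'$.

\begin{proposition}\label{prop:Qc}
Let $p$ be large and $\cc$ a two-sided cell of $\Wq$. There is a quotient $Q_\cc$ of $\V^\kk(\g)$ all of whose composition factors $L(vy_0)$ satisfy $v\preceq\cc$, and one of which has $v\in\cc$.
\end{proposition}
\begin{proof}
Let $B$ be the set of $v\in\Wq$ such that $v\not\preceq\cc$ or $v$ is not shortest in $Wv$. By (C1), if $v\in B$ and $v\preceq_Rv'$, then $v'\in B$. Let $\mathcal J$ be the ideal of morphisms in $\mathcal P$ which factor through a sum of modules $P(v)$ with $v\in B$. It is stable under every $\theta_s$.

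Define $Q_\cc$ as the quotient of $P(1)$ by the images of all maps $P(v)\to P(1)$ with $v\in B$. By projectivity,
\begin{equation}\label{eq:mult}
[Q_\cc:L(vy_0)]=\dim\Hom(P(v),P(1))/\mathcal J.
\end{equation}
So all composition factors have $v\notin B$. They satisfy $v\preceq\cc$ and have dominant integral highest weights for $\g$. Hence $\g$ acts locally finitely on $Q_\cc$, which is therefore a quotient of $\V^\kk(\g)$.

By Theorem \ref{thm:lusztig}, we can choose $w\in\cc$ outside $B$. A reduced word for $w$ gives a composite $\theta$ of functors $\theta_s$ and a split embedding $\iota\colon P(w)\to\theta P(1)$. The identity of $P(w)$ is not in $\mathcal J$, because its endomorphism ring is local and $w\notin B$. So $\iota\notin\mathcal J$.

Let $\theta^*$ be the composite in the reverse order, and $\iota'\colon\theta^*P(w)\to P(1)$ the map adjoint to $\iota$. Since $\iota$ factors through $\theta(\iota')$, we have $\iota'\notin\mathcal J$. Thus the restriction of $\iota'$ to some summand $P(v)$ is not in $\mathcal J$. Then $v\notin B$ and $w\preceq_Rv$, so $v\in\cc$. By \eqref{eq:mult}, $L(vy_0)$ occurs in $Q_\cc$.
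\end{proof}

\begin{corollary}\label{cor:monotone}
Let $\OO$ be the orbit of $f$.
\begin{enumerate}
\item The cell $\cc_{f,\lev}$ does not depend on $\lev$. Thus, for every choice of $\lev$ in \S\ref{sec:qhr}, we have $\dd(\OO)=\OO^\sharp[W_\xi,E_f^\dagger]$.
\item Let $\eta\in\h_\R$ be integral and $E$ a special representation of $W_\eta$. Then
\[
\OO\leq\OO[W_\eta,E^\dagger]\implies\OO^\sharp[W_\eta,E]\leq\dd(\OO).
\]
\end{enumerate}
\end{corollary}
\begin{proof}
By Theorem \ref{thm:criterion} and (R2), for every $\cc$ and every $\lev$,
\begin{equation}\label{eq:test}
f\in X_{Q_\cc}\iff\cc_{f,\lev}\preceq\cc.
\end{equation}
The left-hand side does not involve $\lev$. With \eqref{eq:cf}, this gives (1).

For (2), take $\cc=\cc(\eta,E)$. By Proposition \ref{prop:lower}, the closed set $X_{Q_\cc}$ contains $\OO[W_\eta,E^\dagger]$, hence also $f$. So $\cc_{f,\g}\preceq\cc$ by \eqref{eq:test}. Now apply Theorem \ref{thm:lusztig} and \eqref{eq:cf}.
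\end{proof}

\subsection{Duality}
\begin{lemma}\label{lem:integral}
For every nilpotent orbit $\OO\subset\g$, there are an integral point $\eta\in\h_\R$ and a special representation $E$ of $W_\eta$ such that
\[
\dd(\OO)=\OO^\sharp[W_\eta,E],\qquad\OO\leq\OO[W_\eta,E^\dagger].
\]
\end{lemma}
\begin{proof}
Choose $f\in\OO$ distinguished in a standard Levi subalgebra $\lev$, and use the notation of \S\ref{sec:qhr}. Distinguished elements are even, so $\g_\xi=\lev$. Let $\eta$ agree with $x$ on the simple roots of $\lev$ and vanish on the other simple roots. Then $\eta$ is integral, and $W_\xi=W_\eta\cap W(\lev)$ is a standard parabolic subgroup of $W_\eta$.

Put $E=j_{W_\xi}^{W_\eta}E_f^\dagger$. The equality follows from Corollary \ref{cor:monotone}(1) and the transitivity of $j$.

For a large integer $n$, the weight $\lambda=\kappa\eta+n\rho$ is regular and dominant. Its integral Weyl group is $W_\eta$ for $\g$ and $W_\xi$ for $\lev$. Take $z$ in the cell of $W_\xi$ with label $E_f^\dagger$. By (C4), its cell in $W_\eta$ has label $E$. By Theorem \ref{thm:primitive} and \eqref{eq:richardson}, the variety of the annihilator of $L_\g(z\lambda)$ is the closure of $\OO[W_\eta,E^\dagger]$, and that of $L_\lev(z\lambda)$ contains $f$.

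The second variety is contained in the first. Indeed, up to a character of $\lev$, the module $L_\lev(z\lambda)$ is the top component of $L_\g(z\lambda)$. An element of $U(\g)$ commuting with the centre of $\lev$ acts on it through its Harish-Chandra projection to $U(\lev)$, and this projection restricts symbols to $\lev$. Elements of non-zero weight for the centre have symbols which vanish on $\lev$. This proves the inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:duality}]
Suppose that $\OO'\leq\dd(\OO)$, and take $\eta$ and $E$ as in Lemma \ref{lem:integral}. Let $\eta^\sharp=\eta/q$, viewed in the Cartan subalgebra $\h^*$ of $\g^\sharp$. The root $q_\alpha\alpha^\vee$ takes on it the value
\[
\frac{r_\alpha}{\gcd(q,r_\alpha)}\,\alpha(\eta)\in\Z.
\]
The first factor is an integer coprime to $q_\alpha$. So $\eta^\sharp$ is integral for $\g^\sharp$, and the reflection subgroup attached to it is again $W_\eta$.

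Apply Corollary \ref{cor:monotone}(2) to $\g^\sharp$, the point $\eta^\sharp$ and the special representation $E^\dagger$. Its hypothesis is $\OO'\leq\OO^\sharp[W_\eta,E]$, which holds because the right-hand side is $\dd(\OO)$. We obtain
\[
\OO\leq\OO[W_\eta,E^\dagger]\leq\dd^\sharp(\OO').
\]
The converse follows by exchanging $\g$ and $\g^\sharp$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We return to an arbitrary $p$. By Theorem \ref{thm:criterion}, the reduction $\HH_f(\LL_\kk(\g))$ is non-zero if and only if $\cc_{f,\g}\preceq w_\rho$. By Proposition \ref{prop:vacuum}, Theorem \ref{thm:lusztig} and \eqref{eq:cf}, this means $\OO^\sharp_\kappa\leq\dd(\OO)$. By Theorem \ref{thm:duality}, it is equivalent to $\OO\leq\OO_\kappa$. The last assertion follows from (R2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The first assertion is immediate. The Slodowy slice at $f$ meets $\overline\OO_\kappa$ in a single point exactly when $f\in\OO_\kappa$. By (R2), this is the condition for $\HH_f(\LL_\kk(\g))$ to be non-zero and lisse. By (R1), this reduction is a quotient of $\W^\kk(\g,f)$. When it is non-zero, it maps onto the simple graded quotient, which is then lisse too.
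\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Type $A$}
Let $\g=\sll_N$ and write $N=ap+b$ with $0\leq b<p$. The group $W_{\rho/\kappa}$ permutes the indices within each residue class modulo $p$. By \eqref{eq:maximal}, $\OO_\kappa^\sharp$ is the corresponding Richardson orbit, whose partition is $[p^a,b]$.

This orbit is regular in a Levi subalgebra with blocks $p,\dots,p,b$, and we compute its dual there by Corollary \ref{cor:monotone}(1). For $n=cq+d$ with $0\leq d<q$, let $\sigma(n)$ be the partition $[q^c,d]$. Then $\OO_\kappa$ has the partition
\[
a\,\sigma(p)+\sigma(b),
\]
where partitions are added part by part. For $p\geq N$, this is the orbit $\sigma(N)$ found in \cite{Ara15}. For $q=1$, it is the transpose of $[p^a,b]$.

\subsection{Simply-laced types}
Here $\OO^\sharp_\kappa=\OO^\sharp(\rho/p)$, and $W_{\rho/p}$ is generated by the roots whose height is divisible by $p$. Theorem \ref{thm:main} shows that the principal reduction of $\LL_\kk(\g)$ is non-zero if and only if
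\[
\OO^\sharp(\rho/p)\leq\OO^\sharp(\rho/q).
\]
For instance, let $\g=E_8$ and $24\leq p\leq29$. Exactly one positive root has height divisible by $p$, so $\OO^\sharp_\kappa$ is subregular. For $q=1$, that is $-6\leq\kk\leq-1$, its dual $\OO_\kappa$ is the minimal orbit, in agreement with \cite{AM18a}. For general $q$, the principal reduction is non-zero exactly when $q\geq24$.

\subsection{Non-simply-laced types}
Take $\kk=-2$ and $\g$ of type $G_2$ or $B_3$, so that $\kappa=2$ or $3$. In both cases $W_{\rho/\kappa}$ has order two, and $\OO^\sharp_\kappa$ is subregular. Hence $\OO_\kappa$ is the subregular orbit for $G_2$ and the orbit $[3,1^4]$ for $B_3$. This agrees with the computations in \cite{ADFLM,AM18b}.

\end{document}
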